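\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theointro}{Theorem}
\newenvironment{rk}{\begin{quote}{\bf Remark.}}{\end{quote}}

\title{\bfseries The order of the automorphism group of a curve over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the maximal order of growth of the
automorphism group of a curve of genus $g$ over a fixed finite field $\FF_q$.
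The number of automorphisms defined over $\FF_q$ is
$O\bigl(g\,q^{\frac32\sqrt{\log_q g}}\bigr)$, and for every $q$ this order is
reached by infinitely many curves. The upper bound is reduced to simple groups.
Groups of Lie type in the characteristic of $\FF_q$ are handled by comparing a
derivation with the Frobenius map on equivariant functions, and the other ones
by counting tensor invariants of inertia groups.
\end{abstract}

\tableofcontents

\bigskip
\noindent AMS classification: 14H37, 11G20, 14G15, 14H30, 20D06.

\noindent Keywords: Curves over a finite field, automorphism groups, Hurwitz
bound, wild ramification, finite simple groups.

\section*{Introduction}

Hurwitz's bound $84(g-1)$ for the number of automorphisms of a curve of genus
$g\ge2$ has long been known to fail in characteristic $p$. Over an algebraically
closed field the true maximal order is $g^4$, by Stichtenoth \cite{Sti}, and
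Henn \cite{Henn} has listed the curves with at least $8g^3$ automorphisms. In
these examples, however, the field of definition of the automorphisms grows with
the genus. If $X$ is a curve over $\FF_q$, denote by
\[
\Aut_{\FF_q}(X)
\]
the group of those automorphisms which are defined over $\FF_q$. This is the
group which acts on the codes built from $X$. How large can it be when $q$ is
fixed and $g$ tends to infinity?

Answers are known for special subgroups. For abelian ones, the geometric bound
$4g+4$ of Nakajima \cite{Nak} improves over $\FF_q$ to $O(g/\log g)$, in the
line of the work of Frey, Perret and Stichtenoth \cite{FPS}. Ma and Xing
\cite{MX} made the question for fixed $q$ a subject of its own, and studied
abelian subgroups and subgroups of order prime to $p$. The exact constant in the
abelian case has just been found by Ma, Xing and Xing \cite{MXX}, and solvable
subgroups are the subject of \cite{Solv}. For the full group we know of no
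published upper bound better than the geometric ones.

\bigskip

The purpose of this paper is to find the order of growth of the full group. It
is neither linear nor a power $g^{1+c}$. We work with the quantity
$\chi=(2g-2)/|G|$ attached to an action of a group $G$, which has to be bounded
from below.

\medbreak

Section~\ref{s:setup} fixes the notation and describes the ramification of an
action with small $\chi$. The main case is that of a cover of the projective
line with one wild branch point and at most one tame branch point. The
discussion of the possible types is classical \cite{Sti}, but we need a sharper
estimate in this main case (lemma~\ref{twopoint}).

\medbreak

Section~\ref{s:p} deals with linear groups in characteristic $p$. Its key point
is a lower bound for the different of an \'etale cover of the affine line over
$\FF_q$, in terms of $q$ and of the dimension of a representation of its group
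only (proposition~\ref{affine}). It uses the module of equivariant functions,
with its connection and its Frobenius map, as in Katz \cite[\S4.1]{Katz73}. We
illustrate the bound with trinomials of the kind studied by Abhyankar
\cite{Abh}. They are also behind the towers of Bassa, Beelen, Garcia and
Stichtenoth \cite{BBGS}, and the ramification computation is essentially theirs.
We obtain:

\begin{theointro}
For every prime power $q$, there are curves $X$ over $\FF_q$ of arbitrarily
large genus $g$ such that
\[
|\Aut_{\FF_q}(X)|\ \ge\ \tfrac14\,q^{-3/2}\cdot g\;q^{\frac32\sqrt{\log_q g}}.
\]
\end{theointro}

Section~\ref{s:l} deals with linear groups in the other characteristics. There
we apply the Grothendieck--Ogg--Shafarevich formula to a tensor power of the
adjoint representation. The use of a representation to bound a genus goes back
to Scott \cite{Scott} and, for wild covers, to Guralnick \cite{Gur}. Comparing
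two groups through their tensor invariants is the idea of Larsen's alternative
\cite{Katz04}.

\medbreak

Section~\ref{s:main} puts these estimates together. Over a fixed finite field,
curves of genus $0$ and $1$ have boundedly many automorphisms, and this reduces
the problem to simple groups. Using the classification of finite simple groups,
we prove that the above examples are extremal:

\begin{theointro}
For every prime power $q$ there is a constant $C_q$ such that every curve $X$
of genus $g\ge2$ over $\FF_q$ satisfies
\[
|\Aut_{\FF_q}(X)|\ \le\ C_q\cdot g\;q^{\frac32\sqrt{\log_q g}}.
\]
\end{theointro}

No assumption is made on the group or on the rational points of the curve.

\section{Group actions and their ramification}\label{s:setup}

\subsection{The invariant $\chi$ of an action}

Let $q$ be a power of the prime $p$ and let $\FF$ be an algebraic closure of
$\FF_q$. Curves are smooth, projective and absolutely irreducible. An
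\emph{action} over a field is a pair $(X,G)$, where $X$ is a curve and $G$ is a
finite group of automorphisms of $X$, all of them defined over this field. We put
\[
\chi=\chi(X,G)=\frac{2g(X)-2}{|G|}.
\]

\begin{lem}\label{sub}
Let $(X,G)$ be an action over $\FF_q$.
\begin{enumerate}
\item If $H$ is normal in a subgroup $M$ of $G$, then $(X/H,M/H)$ is an action
over $\FF_q$, and $\chi(X,G)\ge\chi(X/H,M/H)/[G:M]$.
\item If $g(X)\le1$, then $|G|\le\kappa_q:=\max\{q^3,\,24(\sqrt q+1)^2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item follows from the Riemann--Hurwitz formula for $X\to X/H$. In the
second, $X$ has a rational point, so it is $\PP^1$ or an elliptic curve. Hence
$|G|\le|\PGL_2(\FF_q)|$ or $|G|\le24\,|X(\FF_q)|$.
\end{proof}

\subsection{The wild part of the different}

We refer to \cite[Chap.~IV--VI]{Serre} for ramification theory. Let $L/K$ be a
separable extension of degree $n$ of complete discretely valued fields with
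residue field $\FF$, and let $d$ be its different exponent. We put
$\sigma(L/K)=(d-n+1)/n$. This number is non-negative, and it vanishes exactly
when $L/K$ is tame. For $K\subset L\subset M$, the transitivity of the different
reads
\begin{equation}\label{trans}
\sigma(M/K)=\sigma(L/K)+\frac{\sigma(M/L)}{[L:K]}.
\end{equation}
So $\sigma(L/K)$ increases with $L$, and does not change when $L$ is replaced by
a tame extension. Moreover,
\begin{equation}\label{tame}
\sigma(LK'/K')=[K':K]\,\sigma(L/K)\qquad\text{if $K'/K$ is tame.}
\end{equation}

Suppose that $L/K$ is Galois with group $I$. Let $I_i$ and $I^u$ be the
ramification groups in lower and upper numbering. Then $P=I_1$ is a $p$-group,
and $I=P\rtimes C$ with $C$ cyclic of order $m$ prime to $p$. We have
\begin{equation}\label{sigma}
\sigma=\frac1{|I|}\sum_{i\ge1}(|I_i|-1)=\int_0^\infty\Bigl(1-\frac1{|I^u|}\Bigr)du .
\end{equation}

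\begin{lem}\label{local}
The number $|P|\sigma$ is an integer. If $i\ge1$ is the last index with
$I_i\ne1$, then $|I_i|-1\ge m/i$.
\end{lem}

\begin{proof}
The permutation representation of $I$ on $I/C$ restricts to the regular
representation of $P$. Its Swan conductor, which is an integer, is therefore
$\sum_{i\ge1}\frac{|I_i|}{|I|}\,|P|\,(1-|I_i|^{-1})=|P|\sigma$. For the second
claim, $I_i$ embeds in $\FF$ in such a way that $C$ acts through the $i$-th power
of a faithful character \cite[IV, Prop.~9]{Serre}. So the orbits of $C$ on
$I_i\setminus\{1\}$ have length $m/\gcd(m,i)$.
\end{proof}

Let $(X,G)$ be an action over $\FF$ and $Y=X/G$. For $y\in Y$, let $I_y$, $P_y$,
$m_y$, $\sigma_y$ be the above objects at a point of $X$ over $y$. The
Riemann--Hurwitz formula becomes
\begin{equation}\label{RH}
\chi=2g(Y)-2+\sum_y\delta_y,\qquad \delta_y=1-\frac1{|I_y|}+\sigma_y .
\end{equation}
At a branch point $\delta_y\ge1/2$, and at a wild one $\delta_y\ge1$.

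\subsection{Actions with small $\chi$}

\begin{lem}\label{small}
Let $(X,G)$ be an action over $\FF$ with $0<\chi<1/42$. Then $Y=\PP^1$, there
are at most three branch points, one or two of them are wild, and $\sigma_y<2$
for all $y$. Moreover:
\begin{enumerate}
\item\label{small1} $\chi\ge\prod_y|I_y|^{-1}$;
\item\label{small2} if $|P_y|\le B$ for all $y$, then $\chi\ge c(B)$ for some
$c(B)>0$ depending only on $B$;
\item\label{small3} either $\chi\ge1/(3m_y)$ for some wild branch point $y$, or
there is exactly one wild branch point and at most one tame branch point.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertions follow from (\ref{RH}), since Hurwitz's computation gives
$\chi\ge1/42$ for a tame action. Item~\ref{small1} holds because
$|I_y|\delta_y$ is an integer.

By lemma~\ref{local}, in item~\ref{small2} we can write
$\chi=\rho-\sum_{i=1}^n1/a_i$ with $n\le3$, positive integers $a_i$, and
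$\rho\in\frac1D\ZZ$ where $D=B!$. As $\chi>0$, we have $\rho\ge1/D$. If all the
$a_i$ are at least $6D$, then $\chi\ge1/(2D)$. Otherwise we move one term into
$\rho$, whose denominator stays below $6D^2$, and we use induction on $n$.

At a wild point, $\delta_y-1$ is a multiple of $1/|I_y|$ and is at least
$(|P_y|-2)/|I_y|$. Hence it is either zero or at least $1/(3m_y)$. If there are
two wild points $y,y'$, there is no other branch point and
$\chi=(\delta_y-1)+(\delta_{y'}-1)$. If there are one wild point $y$ and two tame
ones, both of these have index $2$, for otherwise $\chi\ge1/6$; so
$\chi=\delta_y-1$. This proves item~\ref{small3}.
\end{proof}

Consider the last case of item~\ref{small3}. We drop the index $y$ at the wild
point, and we denote by $e$ the ramification index at the tame point, with $e=1$
if there is none. Then
\begin{equation}\label{chi2}
\chi=\sigma-\frac1{|I|}-\frac1e .
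\end{equation}

\begin{lem}\label{twopoint}
In this situation, put $\eps=e\sigma-1$. If $\chi>0$ and $|P|\ge8$, then
\[
\chi\ge\min\Bigl\{\frac{\eps}{4e},\ \frac{\eps^2}{12}\Bigr\}.
\]
\end{lem}

\begin{proof}
Put $n=|P|$, $s=n\sigma$, $t=n\eps=se-n$ and $A=\sum_{i\ge2}(|I_i|-1)$. By
lemma~\ref{local} and (\ref{chi2}), $t$ is a positive integer. By (\ref{sigma}),
$sm=n-1+A$. Hence
\[
\chi=\frac{tm-e}{emn},\qquad s(tm-e)=(t-1)n+t(A-2).
\]
If $t\ge2$, this gives
\[
\chi=\frac\eps e\cdot\frac{(t-1)n+t(A-2)}{t(n-1+A)}
\ge\frac\eps e\cdot\frac{n/2-2+A}{n-1+A}\ge\frac\eps{4e}.
\]
If $t=1$, it gives $\chi=(A-2)/\bigl(mn(n+1)\bigr)$, so that $A\ge3$. The last
index $i$ with $I_i\ne1$ is then at least $2$, and $A\ge(i-1)m/i\ge m/2$ by
lemma~\ref{local}. Thus $A-2\ge A/3\ge m/6$ and
$\chi\ge1/(12n^2)=\eps^2/12$.
\end{proof}

\section{Linear groups in characteristic $p$}\label{s:p}

\subsection{\'Etale covers of the affine line}

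\begin{prop}\label{affine}
Let $Z\to\Aff^1$ be a connected finite \'etale Galois cover over $\FF$, with
group $G$, and let $\sigma$ be its invariant at infinity. Let $V$ be a
representation of $G$ over $\FF$, of dimension $k\ge1$, such that neither $V$
nor $V^*$ has a non-zero invariant vector. Let $r=p^n$. Suppose that either $V$
is defined over $\FF_r$, or the cover and all the elements of $G$ are defined
over $\FF_r$. Then
\[
\sigma-1\ge r^{-k/2-3}.
\]
\end{prop}

\begin{proof}
Put $\eps=\sigma-1$. Let $y$ be the coordinate on $\Aff^1$, let $R$ be the ring
of $Z$, and let $\partial$ be the extension of $d/dy$ to $R$. Then
$\partial^p=0$, and the kernel of $\partial$ consists of the $p$-th powers. For
$f\in R$, let $\deg f$ be the maximum of $-v_w(f)/|I|$ over the places $w$ above
infinity, where $I$ is an inertia group there. We have
$\deg(af)=\deg a+\deg f$ for $a\in\FF[y]$. If $\pi$ is a uniformizer at $w$,
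then $v_w(dy/d\pi)=|I|\eps-1$. Therefore
\begin{equation}\label{deriv}
\deg\partial f\le\deg f+\eps .
\end{equation}
The degree of a vector in $R^k$ is the maximum of the degrees of its
coordinates.

Choose a basis of $V$, rational over $\FF_r$ under the first hypothesis. For
$i\in\ZZ$, let $V_i$ be the representation obtained by raising the matrix
entries to the power $p^i$. Put
\[
D_i=(V_i\otimes R)^G,\qquad D_i^*=(V_i^*\otimes R)^G .
\]
These are non-zero $\FF[y]$-modules, stable under $\partial$, and there is a
pairing $D_i\times D_i^*\to R^G=\FF[y]$. We use three properties of the $D_i$,
which hold for the $D_i^*$ as well.
\begin{itemize}
\item A non-zero element has positive degree. Otherwise it would be a constant,
hence an invariant vector of $V_i$.
\item Raising coordinates to the $p$-th power gives a bijection $\varphi$ from
$D_{i-1}$ to the kernel of $\partial$ in $D_i$. It multiplies degrees by $p$.
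\item There is an additive bijection $D_i\to D_{i+n}$ which preserves degrees
and commutes with $\partial$. Under the first hypothesis it is the identity.
Under the second, $R=R_0\otimes_{\FF_r}\FF$, and it is induced by the
automorphism $c\mapsto c^r$ of $\FF$.
\end{itemize}

\medbreak
\noindent\emph{First step: derivatives of small degree.}
Degrees lie in $\frac1{|I|}\ZZ$, so we can choose a non-zero element $f$ of some
$D_a$ whose degree $d$ is minimal among all the $D_i$. By minimality, $f$ is not
in the image of $\varphi$, so $\partial f\ne0$. Let $h=\partial^jf$ be its last
non-zero derivative, where $1\le j\le p-1$. Since $h$ is in the image of
$\varphi$, we get from (\ref{deriv})
\[
pd\le\deg h\le d+j\eps .
\]
Hence $\eps\ge d>0$, and both $h$ and $\partial^{j-1}f$ have degree at most
$p\eps$. By periodicity, every $D_i$ with $i\equiv a\pmod n$ contains elements
$f_i,h_i$ such that
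\[
\partial f_i=h_i,\qquad\partial h_i=0,\qquad\deg f_i\le p\eps,\qquad
0<\deg h_i=\deg h\le p\eps .
\]
In the same way we find a class $b$ modulo $n$, and elements $f_i^*,h_i^*$ of
$D_i^*$ for $i\equiv b\pmod n$, with the same properties.

\medbreak
\noindent\emph{Second step: two orthogonal families.}
Let $L$ be the largest integer such that $2p^{L+1}\eps<1$. For
$0\le i,j\le L$ with $-i\equiv a$ and $-j\equiv b$, put
\[
u_i=\varphi^i(h_{-i})\in D_0,\qquad u_j^*=\varphi^j(h_{-j}^*)\in D_0^*.
\]
The degrees $p^i\deg h$ of the $u_i$ are distinct and lie in $(0,1)$, so they
are distinct modulo $\ZZ$. Hence the $u_i$ are linearly independent over
$\FF(y)$. By Galois descent they remain so over the function field of $Z$. The
same is true of the $u_j^*$.

We claim that $\langle u_i,u_j^*\rangle=0$. By symmetry we may suppose $i\le j$.
The element $w=\varphi^{j-i}(h_{-j}^*)$ of $D_{-i}^*$ satisfies $\partial w=0$.
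The polynomial $\langle f_{-i},w\rangle$ has degree at most
$p\eps+p^{j-i+1}\eps<1$, so it is constant. Its derivative
$\langle h_{-i},w\rangle$ is therefore zero. Raising to the power $p^i$ proves
the claim.

Each family has at least $\lfloor(L+1)/n\rfloor$ members, so
$2\lfloor(L+1)/n\rfloor\le k$. Thus $p^{L+1}<r^{k/2+1}$. By the maximality of
$L$, we conclude that $\eps\ge1/(2p^{L+2})\ge r^{-k/2-3}$.
\end{proof}

\subsection{A lower bound for $\chi$}

\begin{lem}\label{order}
Let $(X,G)$ be an action over $\FF_q$, with $G$ isomorphic to a subgroup of
$\PGL_k(\FF)$. If $y\in Y(\FF_{q^d})$, then $m_y\le q^{dk}$.
\end{lem}

\begin{proof}
Replacing $q$ by $q^d$, we may suppose $d=1$. Let $\gamma$ generate a complement
$C$ of $P_y$ in $I_y$. A Frobenius element at $y$ lies in $G$, normalizes $I_y$
and acts on $I_y/P_y$ by the $q$-th power. All complements of $P_y$ are conjugate
in $I_y$, so $\gamma$ is conjugate to $\gamma^q$ in $G$.

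Lift $\gamma$ to a matrix, which is diagonalizable, and let $\Lambda$ be the set
of its eigenvalues. Then $\{\lambda^q:\lambda\in\Lambda\}=z\Lambda$ for some
scalar $z$. Rescaling the lift, we can arrange that $z=1$. If $j_1,j_2,\dots$
are the lengths of the orbits of $\lambda\mapsto\lambda^q$ on $\Lambda$, the
order of $\gamma$ divides $\prod_i(q^{j_i}-1)\le q^k$.
\end{proof}

\begin{prop}\label{defining}
Let $S$ be a non-abelian simple group which is an absolutely irreducible
subgroup of $\PGL_k(\FF_{Q'})$, where $Q'$ is a power of $p$. Let $E$ be the
largest order of an element of $S$ of order prime to $p$, and put
$r=\min\{q,Q'\}$. For any action $(X,S)$ over $\FF_q$ with $g(X)\ge2$, we have
\[
\frac1\chi\le C\max\Bigl\{\min(q^k,E)\,r^{k/2+3},\ \ r^{k+6},\ \ \min(q^{2k},E)\Bigr\},
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
We may suppose $\chi<\min\{1/42,c(7)\}$ and use lemma~\ref{small}. There are at
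most two wild branch points, so they are defined over $\FF_{q^2}$. If
$\chi\ge1/(3m_y)$ for one of them, lemma~\ref{order} gives the result.

Otherwise, there is one wild branch point, with $|P|\ge8$, and at most one tame
branch point. Both are rational over $\FF_q$. We choose a coordinate $x$ on $Y$
which is $\infty$ at the first and $0$ at the second. By lemma~\ref{order},
$e\le\min(q^k,E)$. By Abhyankar's lemma, the pullback of $X\to Y$ under $x=y^e$
is \'etale over the affine line. It gives a homomorphism
$\pi_1(\Aff^1_{\FF_q})\to S$. The image of the geometric fundamental group is
normal in $S$ with cyclic quotient, hence equal to $S$.

Let $\tilde S$ be the derived subgroup of the preimage of $S$ in
$\GL_k(\FF_{Q'})$. It is absolutely irreducible, and it is a perfect central
extension of $S$ by a group $T$ of order prime to $p$. The obstruction to
lifting our homomorphism to $\tilde S$ lies in
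\[
H^2(\pi_1(\Aff^1_{\FF_q}),T)\subset H^2_{\text{\'et}}(\Aff^1_{\FF_q},T)
=H^2(\FF_q,T)=0 .
\]
So a lift exists. Since $\tilde S$ is perfect and $T$ is central, it is again
surjective on the geometric fundamental group. We have obtained a geometrically
connected \'etale $\tilde S$-cover of the affine line over $\FF_q$. By
(\ref{trans}) and (\ref{tame}), its invariant at infinity is $e\sigma$.
Proposition~\ref{affine} applies both with $q$ and with $Q'$, and gives
$e\sigma-1\ge r^{-k/2-3}$. Lemma~\ref{twopoint} finishes the proof.
\end{proof}

\subsection{Illustration with trinomial curves}

For $\PGL_k(\FF_q)$, the bound of proposition~\ref{defining} has order
$q^{3k/2}$. We now show that this is attained. We use the following theorem of
Kantor \cite{Kantor}: a subgroup of $\GL_k(\FF_q)$ which contains a Singer cycle
$\FF_{q^k}^*$ has a naturally embedded $\GL_{k/s}(\FF_{q^s})$ as a normal
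subgroup, for some divisor $s$ of $k$.

\begin{prop}\label{example}
Let $k=2j+1$ be a prime different from $p$. There is an action
$(X,\PGL_k(\FF_q))$ over $\FF_q$ with $\chi<4q^{-3j}$.
\end{prop}

\begin{proof}
The integers $e=(q^k-1)/(q-1)$ and $e'=(q^k-q^j)/(q-1)$ are coprime. Choose
integers $\alpha,\beta$ with $\alpha e-\beta e'=1$. The roots of
\[
F(T)=T^{q^k}+x^\alpha T^{q^j}+x^\beta T\ \in\ \FF_q(x)[T]
\]
form an $\FF_q$-vector space $V$ of dimension $k$. The action of the Galois
group on $\PP(V)$ defines a Galois cover $X$ of the $x$-line, unramified outside
$0$ and $\infty$, whose group lies in $\PGL(V)$. Put $x=t^{q^k-1}$ and
$y=t^{q-1}$, so that $x=y^e$. Then
\[
F(t^\beta T)=t^{\beta q^k}F_y(T),\qquad F_y(T)=T^{q^k}+yT^{q^j}+T .
\]
In particular, the pullback of $X$ to the $y$-line is the cover defined in the
same way by $F_y$.

\medbreak
\noindent\emph{Ramification at $0$.}
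The roots of $F_y$ lie in $\FF[[y]]$. Their constant terms identify $V$ with
$\{c:c^{q^k}+c=0\}$, which is a line over $\FF_{q^k}$. The element
$t\mapsto\zeta t$ of the inertia group, where $\zeta\in\FF_{q^k}^*$, acts on this
line by $\zeta^\beta$. As $\beta$ is prime to $e$, the inertia group of $X$ at
$0$ is $\FF_{q^k}^*/\FF_q^*$, of order $e$.

\medbreak
\noindent\emph{Ramification at $\infty$.}
We work over $K=\FF((1/y))$, with the valuation such that $v(y)=-1$. The roots
of $F_y$ of positive valuation form a subspace $W$ of dimension $j$. The other
roots have valuation $-1/(q^k-q^j)$, so the splitting field $L$ of $F_y$ is
wildly ramified. Scalars have order prime to $p$, so $X$ is wildly ramified too.

Let $w^{q^j-1}=-1/y$. By Hensel's lemma, $W/w$ consists of integers of $K(w)$,
and it reduces bijectively onto $\FF_{q^j}$. Put $A(u)=\prod_{a\in W/w}(u-a)$,
an additive polynomial. When $T$ runs through the roots of $F_y$, the values
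$\gamma=A(T/w)$ form an additive group, stable under the Galois group of $K(w)$.
All its non-zero elements have valuation $-\nu$, where
\[
\nu=\frac{q^j}{q^k-q^j}+\frac{q^j}{q^j-1}=1+\frac1{q^j-1}+\frac1{q^{j+1}-1}.
\]
A wild inertia element $\tau$ satisfies $v(\tau\gamma-\gamma)>v(\gamma)$ for
$\gamma\ne0$, so it fixes $\gamma$. Hence $w$ and all the $\gamma$ lie in a tame
extension $K'$ of $K$.

Let $H$ be a subgroup of index $p$ in $W/w$, and put $B(u)=\prod_{a\in H}(u-a)$.
Then $A=B^p-b^{p-1}B$, where the unit $b$ is the value of $B$ at an element of
$W/w$ outside $H$. So $z=B(T/w)/b$ satisfies $z^p-z=\gamma/b^p$. As $H$ and $T$
vary, these elements generate $LK'$ over $K'$. The upper ramification breaks of
$LK'/K'$ are therefore at most $[K':K]\,\nu$. By (\ref{sigma}) and (\ref{tame}),
$\sigma(L/K)\le\nu$, and the invariant of $X$ at $x=\infty$ satisfies
$e\sigma\le\nu$.

\medbreak
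\noindent\emph{Conclusion.}
The preimage in $\GL(V)$ of the geometric Galois group contains a Singer cycle,
and its order is divisible by $p$. The normalizer of a Singer cycle has order
$k(q^k-1)$, which is prime to $p$. Since $k$ is prime, Kantor's theorem shows
that the geometric group is the whole of $\PGL(V)$. So $X$ is absolutely
irreducible and $\PGL_k(\FF_q)$ acts on it over $\FF_q$. Finally, (\ref{chi2})
gives $\chi<(\nu-1)/e\le4q^{-j}q^{-2j}$.
\end{proof}

\section{Linear groups in the other characteristics}\label{s:l}

Throughout this section we use the following notation.

\begin{quote}
{\bfseries Hypotheses.} {\em The field $\Omega$ is an algebraic closure of
$\FF_\ell$ for a prime $\ell\ne p$. The group $\PGL_k(\Omega)$ acts by
conjugation on the matrix algebra $U=M_k(\Omega)$, and hence on
$W=U^{\otimes3}$. Actions on curves are over $\FF$.}
\end{quote}

\subsection{Tensor invariants of inertia groups}

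\begin{lem}\label{tensor}
Let $I\subset\PGL_k(\Omega)$ be a finite group with a normal $p$-subgroup $P$
such that $I/P$ is cyclic. If $c=\dim W^I$, then $k\le c^c$.
\end{lem}

\begin{proof}
We use induction on $k$. Note that a cyclic group acting on $N$ points has at
least $N$ orbits on ordered pairs. If $P=1$, then $U^I$ is the commutant of a
single matrix, so $c\ge\dim U^I\ge k$.

Otherwise, let $A$ be a minimal non-trivial normal subgroup of $I$ contained in
the centre of $P$. Choose a lift $u_a\in\GL_k(\Omega)$ of each $a\in A$. The
commutators of the $u_a$ define an alternating pairing on $A$. Its radical is
normal in $I$, so the pairing is either trivial or non-degenerate. In each case
we find an integer $t$ with $2\le t\le c$, and a group of the same kind as $I$
acting on a matrix algebra $U_1$ of size $k_1$, where $k/t\le k_1<k$, whose
invariants in $U_1^{\otimes3}$ have dimension $c_1\le c-1$. Then
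$k\le c\,c_1^{c_1}\le c^c$.

\medbreak
\noindent\emph{The pairing is trivial.}
The $u_a$ generate a commutative semisimple algebra, whose primitive idempotents
$e_1,\dots,e_t$ are permuted by $I$. Here $t\ge2$. Let $e_1$ have the largest
rank $k_1$, and let $J$ be its stabilizer in $I$. An element of $P$ multiplies
each $u_a$ by a scalar, and if it fixes $e_1$ these scalars are equal to $1$. So
$J\cap P$ fixes all the $e_i$, and $J$ permutes them through a cyclic group.
Hence $I$ has at least $t$ orbits on the tensors $e_h\otimes e_i\otimes e_j$,
and $c\ge t$.

Let $U_1=e_1Ue_1$. Summation over $I/J$ embeds $(U_1^{\otimes3})^J$ in $W^I$.
The image lies in $\bigoplus_i(e_iUe_i)^{\otimes3}$, so it does not contain
$1\otimes1\otimes1$. Thus $c_1\le c-1$.

\medbreak
\noindent\emph{The pairing is non-degenerate.}
The $u_a$ form a basis of a matrix algebra $U_0$ of size $t$, where $t^2=|A|$.
Its commutant $U_1$ has size $k/t$, both algebras are stable under $I$, and
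$U=U_0\otimes U_1$. The tensors
\[
u_a\otimes u_b\otimes(u_au_b)^{-1},\qquad a,b\in A,
\]
are linearly independent and do not depend on the lifts. The group $I$ permutes
them through $I/P$. So $\dim(U_0^{\otimes3})^I\ge t^2$, and $c\ge t^2c_1$.
\end{proof}

\subsection{Representations of large dimension}

\begin{prop}\label{large}
Let $c_0\ge1$ be an integer and let $k>(2c_0+1)^{2c_0+1}$. Let $G$ be a finite
subgroup of $\PGL_k(\Omega)$ with $\dim W^G\le c_0$. Then every action $(X,G)$
with $g(X)\ge2$ satisfies $\chi\ge k^{-18}$.
\end{prop}

\begin{proof}
We may suppose $\chi<1/42$. If $|I_y|<k^6$ for all $y$, item~\ref{small1} of
lemma~\ref{small} gives the result. So let $y_0$ be a point with
$|I_{y_0}|\ge k^6=\dim W$.

We first check that every ramification group $H=(I_y)_i$, for $i\ge0$, satisfies
\begin{equation}\label{positive}
\dim W^H\ge\frac{\dim W}{|H|}.
\end{equation}
The Brauer character of $U$ is non-negative, since its value at an element is
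the squared modulus of the Brauer trace of a lift. So is the Brauer character of
$W$, and this proves (\ref{positive}) for any group of order prime to $\ell$. In
general, $H$ has a normal subgroup $H'$ of order prime to $\ell$ such that
$H/H'$ is a cyclic $\ell$-group. The Jordan blocks of a generator on $W^{H'}$
have size at most $[H:H']$, and (\ref{positive}) follows.

Consider $W$ as a local system on the complement of the branch locus in
$Y=\PP^1$, and take its direct image on $Y$. Since $W$ is self-dual, the
cohomology of this sheaf has dimension $\dim W^G$ in degrees $0$ and $2$. Its
Euler characteristic is thus at most $2c_0$. The Grothendieck--Ogg--Shafarevich
formula \cite{Ray} expresses this Euler characteristic, and gives
\[
2\dim W-\sum_y\sum_{i\ge0}\frac{|(I_y)_i|}{|I_y|}\codim W^{(I_y)_i}\le2c_0 .
\]
By (\ref{positive}), the term of index $(y,i)$ is at most
$\dim W\,(|(I_y)_i|-1)/|I_y|$, and these bounds add up to $(\chi+2)\dim W$. The
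term of index $(y_0,0)$ is smaller than its bound by at least
$\dim W^{I_{y_0}}-1$. Therefore
\[
k^6\chi\ge\dim W^{I_{y_0}}-1-2c_0 .
\]
By lemma~\ref{tensor}, the right-hand side is at least $1$.
\end{proof}

\subsection{Representations of bounded dimension}

\begin{prop}\label{bounded}
Let $G$ be a finite subgroup of $\PGL_k(\Omega)$. For every action $(X,G)$ with
$g(X)\ge2$, the number $\chi$ is at least a positive constant depending only on
$k$ and $p$.
\end{prop}

\begin{proof}
We may suppose $\chi<1/42$. By item~\ref{small2} of lemma~\ref{small}, it is
enough to bound the order of a wild inertia group $P\subset I$. Let $L/K$ be the
local extension, so that $\sigma(L/K)<2$.

The solvable group $I$ acts faithfully on $U$. By Mal'cev's theorem
\cite[Theorem~3.6]{Weh}, it has a subgroup $I'$ which is triangular in some
basis of $U$, and whose index is at most a number $\mu$ depending only on $k$.
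Let $K'$ be the fixed field of $I'$. By (\ref{trans}), $\sigma(L/K')\le2\mu$.

Suppose that a character of $I'$ has order divisible by $p^a$. Then $L$ contains
a cyclic extension of $K'$ of degree $p^a$. It has $a$ distinct upper breaks,
which are positive integers by the Hasse--Arf theorem. So its invariant $\sigma$
is at least $a/2$ by (\ref{sigma}), and $a\le4\mu$. As $\ell\ne p$, the $k^2$
diagonal characters of $I'$ on $U$ separate the elements of $P\cap I'$. Hence
$|P|\le\mu\,p^{4\mu k^2}$.
\end{proof}

\section{Application to the size of automorphism groups}\label{s:main}

We put $\lambda=\log q$. Constants implied by $O_q$ depend only on $q$.

\subsection{Simple groups}

The next proposition is the only place where the classification of finite simple
groups is needed. For the natural modules and the orders of the classical
groups, see \cite[Chap.~2 and~5]{KL}.

\begin{prop}\label{simple}
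Let $(X,S)$ be an action over $\FF_q$, with $g(X)\ge2$ and $S$ a non-abelian
simple group. Then
\[
\log(1/\chi)\le\tfrac32\sqrt{\lambda\log|S|}+O_q(1).
\]
\end{prop}

\begin{proof}
Since $\chi\ge2/|S|$, we can discard finitely many groups. We can also discard
the groups of Lie type which have a non-trivial absolutely irreducible
projective representation of bounded dimension in their own characteristic. For
them $1/\chi=O_q(1)$, by proposition~\ref{defining} in characteristic $p$ and by
proposition~\ref{bounded} otherwise. This covers the exceptional groups, which
have one of dimension at most $248$. There remain the alternating groups of
large degree $k$, and the classical groups whose natural module has large
dimension $k$. Orthogonal groups of odd dimension in characteristic $2$ are
counted as symplectic groups.

\medbreak
\noindent\emph{Alternating groups, and classical groups in characteristic
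$\ell\ne p$.}
Embed $S$ in $\PGL_k(\Omega)$ by its natural module. For an alternating group,
this means the permutation module in any characteristic $\ell\ne p$. Then $S$
contains an alternating group $A_n$, with $n\ge(k-2)/2$, which permutes a basis
with at most four orbits, each of them natural or trivial. Indeed, when there is
a form, one permutes the pairs of a hyperbolic basis and fixes the anisotropic
part, of dimension at most $2$.

For this subgroup, $W$ is the permutation module on the $6$-tuples of basis
vectors. If $n\ge8$, then $A_n$ has $203$ orbits on $\{1,\dots,n\}^6$, and so
$\dim W^S\le203\cdot4^6$. Proposition~\ref{large} gives $\chi\ge k^{-18}$ for
$k$ large. As $k=O(\log|S|)$, this is more than enough.

\medbreak
\noindent\emph{Classical groups in characteristic $p$.}
Put $b=\log Q$ if $S$ is $\operatorname{PSL}_k(Q)$ or $\operatorname{PSU}_k(Q)$,
and $b=\frac12\log Q$ if $S$ is a symplectic or orthogonal group over $\FF_Q$.
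The natural module is defined over a field $\FF_{Q'}$ with $\log Q'\le2b$. For
$k$ large, the order formulas give
\begin{equation}\label{size}
\log|S|\ge(k-1)^2b .
\end{equation}
An element of order prime to $p$ comes from a maximal torus of the corresponding
general linear, unitary, symplectic or special orthogonal group. This torus is a
product of cyclic groups of orders $Q^{j_i}\pm1$, with
$\sum_ij_i\log Q\le kb$. Its exponent divides the product of the distinct
numbers among these orders. Since $\prod_{j\ge1}(1+2^{-j})<3$, we get
$\log E\le kb+\log3$ in the notation of proposition~\ref{defining}. That
proposition now gives $\log(1/\chi)\le kM+O_q(1)$, where
\[
M=\max\bigl\{\min(\lambda,b)+\min(\lambda/2,b),\ \ \min(\lambda,2b),\ \
\min(2\lambda,b)\bigr\}.
\]

We claim that $M\le\frac32\sqrt{\lambda b}$. The last two terms are at most
$\sqrt{2\lambda b}$. The first one is at most $2b$, which suffices if
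$b\le\lambda/4$, and at most $3\lambda/2$, which suffices if $b\ge\lambda$. In
between, it is at most
\[
b+\frac\lambda2=\frac32\sqrt{\lambda b}
+\bigl(\sqrt b-\sqrt\lambda\bigr)\Bigl(\sqrt b-\frac{\sqrt\lambda}2\Bigr)
\le\frac32\sqrt{\lambda b}.
\]
We also have $M\le2\lambda$. Hence
$\log(1/\chi)\le\frac32(k-1)\sqrt{\lambda b}+O_q(1)$, and we conclude by
(\ref{size}).
\end{proof}

\subsection{Arbitrary groups}

\begin{theo}\label{upper}
For every prime power $q$ there is a constant $C_q$ such that every curve $X$
of genus $g\ge2$ over $\FF_q$ satisfies
\[
|\Aut_{\FF_q}(X)|\le C_q\cdot g\;q^{\frac32\sqrt{\log_q g}}.
\]
\end{theo}

\begin{proof}
Put $a=\frac32\sqrt\lambda$. We first prove that every action $(X,G)$ over
$\FF_q$ with $g(X)\ge2$ satisfies
\begin{equation}\label{goal}
\log(1/\chi)\le a\sqrt{\log|G|}+O_q(1).
\end{equation}
Let $N$ be maximal among the normal subgroups of $G$ such that $g(X/N)\ge2$. By
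lemma~\ref{sub}, it is enough to prove (\ref{goal}) for $(X/N,G/N)$. So we may
suppose $N=1$, and also $G\ne1$. Let $M$ be a minimal normal subgroup of $G$.
Then $g(X/M)\le1$, so that $[G:M]\le\kappa_q$ and
$\chi(X,G)\ge\chi(X,M)/\kappa_q$.

If $M$ is abelian, Nakajima's bound $|M|\le4g(X)+4$ \cite{Nak} gives
$\chi(X,M)\ge1/6$. Otherwise $M=S^t$ for a non-abelian simple group $S$. The
group $G/M$ permutes the factors transitively, so $t\le\kappa_q$. Let $H$ be the
product of $t-1$ of the factors. If $g(X/H)\le1$, then $|S|\le\kappa_q$, so
$|M|$ is bounded in terms of $q$ and $\chi(X,M)\ge2/|M|$ suffices. If
$g(X/H)\ge2$, then $\chi(X,M)\ge\chi(X/H,S)$, and proposition~\ref{simple}
applies. This proves (\ref{goal}).

Now take $G=\Aut_{\FF_q}(X)$ and $u=\log|G|$. Since $|G|=(2g-2)/\chi$, inequality
(\ref{goal}) gives $u\le v+a\sqrt u$, where $v=\log g+c$ for some $c\ge0$
depending only on $q$. Hence $\sqrt u\le\sqrt v+a$, and
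\[
u\le v+a\sqrt v+a^2\le\log g+a\sqrt{\log g}+O_q(1).
\]
This is the theorem, because $a\sqrt{\log g}=\frac32\lambda\sqrt{\log_qg}$.
\end{proof}

\begin{theo}\label{lower}
For every prime power $q$, there are curves $X$ over $\FF_q$ of arbitrarily
large genus $g$ such that
\[
|\Aut_{\FF_q}(X)|\ge\tfrac14\,q^{-3/2}\cdot g\;q^{\frac32\sqrt{\log_q g}}.
\]
\end{theo}

\begin{proof}
Let $(X,G)$ be the action of proposition~\ref{example} for a large prime
$k=2j+1$. Then $|G|>\kappa_q$, so $g\ge2$. By theorem~\ref{upper}, $g$ tends to
infinity with $k$. We have $g\le2g-2=\chi|G|<q^{k^2}$, so that
$\sqrt{\log_qg}<k$. Therefore
\[
\frac{|G|}g\ge\frac1\chi>\frac14\,q^{3(k-1)/2}
\ge\frac14\,q^{-3/2}\,q^{\frac32\sqrt{\log_qg}}.\qedhere
\]
\end{proof}

\begin{rk}
Theorems~\ref{upper} and~\ref{lower} say that the maximum of
$|\Aut_{\FF_q}(X)|$ over the curves of genus $g$, divided by
$g\,q^{\frac32\sqrt{\log_qg}}$, has a finite and positive upper limit. We do not
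determine this limit, and we do not claim that this order is reached in every
genus. The constant $C_q$ given by the proof is very large.
\end{rk}

\begin{thebibliography}{99}

\bibitem{Abh}
S.~S. Abhyankar, \emph{Nice equations for nice groups}, Israel J. Math.
\textbf{88} (1994), 1--23.

\bibitem{BBGS}
A.~Bassa, P.~Beelen, A.~Garcia and H.~Stichtenoth, \emph{Towers of function
fields over non-prime finite fields}, Mosc. Math. J. \textbf{15} (2015), 1--29.

\bibitem{FPS}
G.~Frey, M.~Perret and H.~Stichtenoth, \emph{On the different of abelian
extensions of global fields}, Coding theory and algebraic geometry, Lecture
Notes in Math. \textbf{1518}, Springer, 1992, 26--32.

\bibitem{Gur}
R.~M. Guralnick, \emph{Monodromy groups of coverings of curves}, Galois groups
and fundamental groups, MSRI Publ. \textbf{41}, Cambridge Univ. Press, 2003,
1--46.

\bibitem{Henn}
H.-W. Henn, \emph{Funktionenk\"orper mit gro{\ss}er Automorphismengruppe},
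J. Reine Angew. Math. \textbf{302} (1978), 96--115.

\bibitem{Kantor}
W.~M. Kantor, \emph{Linear groups containing a Singer cycle}, J. Algebra
\textbf{62} (1980), 232--234.

\bibitem{Katz73}
N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms},
Modular functions of one variable III, Lecture Notes in Math. \textbf{350},
Springer, 1973, 69--190.

\bibitem{Katz04}
N.~M. Katz, \emph{Larsen's alternative, moments, and the monodromy of Lefschetz
pencils}, Contributions to automorphic forms, geometry, and number theory, Johns
Hopkins Univ. Press, 2004, 521--560.

\bibitem{KL}
P.~Kleidman and M.~Liebeck, \emph{The subgroup structure of the finite classical
groups}, London Math. Soc. Lecture Note Ser. \textbf{129}, Cambridge Univ.
Press, 1990.

\bibitem{MX}
L.~Ma and C.~Xing, \emph{The asymptotic behavior of automorphism groups of
function fields over finite fields}, Trans. Amer. Math. Soc. \textbf{372}
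(2019), 35--52.

\bibitem{MXX}
L.~Ma, C.~Xing and Z.~Xing, \emph{Asymptotically optimal bounds for abelian
automorphism groups and rational places of function fields over finite fields},
arXiv:2612.33154 (2026).

\bibitem{Nak}
S.~Nakajima, \emph{On abelian automorphism groups of algebraic curves},
J. London Math. Soc. (2) \textbf{36} (1987), 23--32.

\bibitem{Ray}
M.~Raynaud, \emph{Caract\'eristique d'Euler--Poincar\'e d'un faisceau et
cohomologie des vari\'et\'es ab\'eliennes}, S\'eminaire Bourbaki, expos\'e 286
(1965).

\bibitem{Scott}
L.~L. Scott, \emph{Matrices and cohomology}, Ann. of Math. (2) \textbf{105}
(1977), 473--492.

\bibitem{Serre}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Math. \textbf{67}, Springer,
1979.

\bibitem{Sti}
H.~Stichtenoth, \emph{\"Uber die Automorphismengruppe eines algebraischen
Funktionenk\"orpers von Primzahlcharakteristik I}, Arch. Math. \textbf{24}
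(1973), 527--544.

\bibitem{Weh}
B.~A.~F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\bibitem{Solv}
\emph{On solvable automorphism groups of function fields over finite fields},
preprint, arXiv:2610.16751 (2026).

\end{thebibliography}

\end{document}
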